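\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{constr}[equation]{Construction}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\mc}{\mathcal}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Mbar}{\overline{\mathcal M}}

\title[Torsion in the cohomology of smooth projective $\Z$-schemes]{Torsion and the integral Hodge conjecture for smooth projective schemes over $\Z$}
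\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11G35, 14C30, 14H10, 55S10}

\begin{document}

\begin{abstract}
We construct a smooth projective scheme over $\Z$ whose singular cohomology has $2$-torsion, and a smooth projective scheme over $\Z$ for which the integral Hodge conjecture fails. Both come from compactified moduli spaces of pointed curves of genus one. These spaces carry a mod $2$ cohomology class which, in a prescribed range of degrees, detects every Steenrod operation detected by the generator of $H^1(B\Z/2;\F_2)$. As an application, we obtain a variety with good reduction everywhere whose reduction modulo every odd prime violates the integral Tate conjecture.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective scheme over $\Z$, so that $X_\Q$ is a variety with good reduction at every prime. Such schemes are scarce. The problem of finding out what they can look like was raised by Shafarevich for curves, and by Grothendieck and Mazur in general; see \cite[pp.~242--243]{Maz86}, and \cite{BMP26} for a recent account.

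Most of the known results are obstructions. Fontaine and Abrashkin proved that $h^{i,j}(X_\Q)=0$ if $i\neq j$ and $i+j\leq 3$ \cite{Fon93,Abr90}, and Schr\"oer proved that $X_\Q$ cannot be an Enriques surface \cite{Sch23}. The standard examples are flag varieties, toric varieties and Hilbert schemes of points on rational surfaces, along with the products, projective bundles and blow-ups built out of them. Their integral cohomology is torsion-free and spanned by algebraic classes. Some Fano examples of a different kind were found in \cite{IKTT24}.

Here we consider the following case of the problem. Can $H^*(X(\CC);\Z)$ have torsion, and can it contain Hodge classes that are not algebraic? We know of no example of either in the literature. Over a field, both phenomena are exhibited by the Godeaux--Serre varieties \cite{Ser58}, which approximate classifying spaces of finite groups. Atiyah and Hirzebruch used them to disprove the integral Hodge conjecture \cite{AH62}. Their construction depends on Bertini's theorem, which is not available over $\Z$: it is not even known whether any hypersurface of degree at least $3$ and positive relative dimension is smooth over $\Z$, and standard conjectures exclude this in dimensions up to $553$ \cite{Che26}.

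\subsection*{Main results}

We answer both questions affirmatively.

\begin{thm}\label{main}
(1) There is a smooth projective $\Z$-scheme $X$ of relative dimension $54$ such that $H^{55}(X(\CC);\Z)$ contains an element of order $2$.

(2) There is a smooth projective $\Z$-scheme $X'$ of relative dimension $292$ such that $H^{292}(X'(\CC);\Z)$ contains an element of order $2$ which is not the class of an algebraic cycle. In particular, the integral Hodge conjecture fails for $X'_\CC$.
\end{thm}

\noindent The geometric fibers of $X$ and $X'$ are connected. Theorem \ref{main} follows from a statement which can stand in for the Godeaux--Serre approximation of $B\Z/2$ in arguments with Steenrod operations. Write $H^*(B\Z/2;\F_2)=\F_2[u]$, with $u$ of degree $1$.

\begin{thm}\label{steenrod}
Let $N\geq 1$ be odd, let $2^t>N$, and let $n$ be an integer such that
\begin{equation}\label{bound}
n\equiv 2 \pmod{2^t},\qquad n\geq 2+\tfrac{18}{\pi}(N+2)^2.
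\end{equation}
Then there exist a smooth projective $\Z$-scheme $\widetilde X_n$, birational to $\mc M_{1,n}$, and a class $y\in H^n(\widetilde X_n(\CC);\F_2)$ with the following property. If $\theta$ is a homogeneous element of degree at most $N$ of the mod $2$ Steenrod algebra and $\theta(u)\neq 0$, then $\theta(y)\neq 0$.
\end{thm}

\begin{rmk}
Our method produces torsion only at the prime $2$, and only in high degree. We do not know whether a smooth projective $\Z$-scheme can have odd torsion in its cohomology, a non-trivial fundamental group, or torsion in $H^3$. We make no claim that the dimensions in Theorem \ref{main} are the smallest possible.
\end{rmk}

The proof of Theorem \ref{steenrod} has an algebro-geometric part and a topological part.

\textit{Part 1. Trading a stack for a scheme.} Let $\mc Y_n$ be the stack of nodal curves with trivial dualizing sheaf, equipped with $n$ marked points which may coincide and which meet every component. It is smooth and proper over $\Z$ by work of Hassett \cite{Has03}, but it is not a scheme. We discard the curves with fewer than five distinct marked points, and admit in their place non-nodal curves with at most four components. This stability condition belongs to the family introduced by Smyth \cite{Smy11}, who works over $\Z[1/6]$. Using the coordinates of Lekili and Polishchuk \cite{LP19}, we show in Section \ref{sec:model} that it defines a smooth proper scheme $X_n$ over all of $\Z$, with a smooth projective blow-up $\widetilde X_n$. Over $\CC$, both $\mc Y_n$ and $X_n$ are obtained from one smooth stack by deleting strata of the form $[\A^r/\Gm]$. This lets us move classes of even degree from $\mc Y_n$ to $X_n$ without losing their Steenrod operations of odd degree (Section \ref{sec:comparison}). Stratifications have been used in this way since Atiyah and Bott \cite{AB83}, and wall-crossing through Smyth's spaces was applied to integral Chow rings, for small $n$, in \cite{BDL24}.

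\textit{Part 2. Classes supported near the cusp.} A general fiber of $\mc Y_n$ over the $j$-line is $[E^{n-1}/\{\pm1\}]$, where $E$ is an elliptic curve, and the group $\{\pm 1\}$ supplies the class $u$. A class on the fiber which is invariant under the monodromy around the cusp gives a class on $\mc Y_n$ through the Mayer--Vietoris boundary map. The latter is non-zero unless the former is a sum of two classes, one extending over the affine $j$-line and the other extending over the cusp. In Section \ref{sec:nodal} we work in a summand of the cohomology of the fiber, where classes of the first kind fill about a third of the invariants and classes of the second kind fill at most about a half. For large $n$ there is therefore something left over. For earlier work on torsion in fiber products of elliptic fibrations, in dimension three, see Schoen \cite{Sch13}.

\subsection*{Applications to algebraic cycles}

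In Section \ref{sec:applications} we deduce Theorem \ref{main} by means of the Atiyah--Hirzebruch obstruction. The same obstruction shows that the integral Tate conjecture fails for $X'_{\overline\F_p}$ for every odd prime $p$ (Corollary \ref{tate}). We also show that the examples may be taken to be rational varieties, and that every non-zero mod $2$ Steenrod operation acts non-trivially on the cohomology of some smooth projective $\Z$-scheme.

\section{Preliminaries}

\subsection{Curves of genus one}

By a \emph{genus one curve} over a scheme $S$ we mean a flat, projective, finitely presented morphism $C\to S$ whose geometric fibers are reduced connected curves with trivial dualizing sheaf. The direct image $\lambda$ of $\omega_{C/S}$ is then a line bundle on $S$, and it pulls back to $\omega_{C/S}$.

\begin{lemma}\label{types}
A genus one curve $C$ over an algebraically closed field is of one of the following types.
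\begin{enumerate}
\item[(a)] It is \emph{nodal}: either smooth, or a cycle of one or more rational curves.
\item[(b)] It is a \emph{star}: it has a single singular point, which is not a node and lies on every component, and the complement of this point is a disjoint union of affine lines. The $\delta$-invariant of the singular point equals the number of components.
\end{enumerate}
\end{lemma}

\begin{proof}
This is well known (see \cite{Smy11}); we recall why it holds in every characteristic. Let $\omega$ generate $\omega_C$. If all singularities are nodes, the normalization of each component has genus one and no point over a node, or genus zero and two such points. This gives (a).

In general, let $\Gamma$ be the graph whose vertices are the components and the singular points of $C$, with an edge for each branch at a singular point. If $g_i$ are the geometric genera of the components and $m_x$ is the number of branches at $x$, then
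\[1=\sum_i g_i+b_1(\Gamma)+\sum_x(\delta_x-m_x+1),\]
and all terms are non-negative. A singularity with $\delta_x=m_x-1$ is a union of coordinate axes, and is Gorenstein only if it is a node. Suppose that $x$ is not a node. Then $\delta_x=m_x$, all components are rational, $\Gamma$ is a tree, and any other singular point is a separating node. The form $\omega$ would have non-zero residue on a branch of such a node, contradicting the residue theorem on one side of it. This gives (b).
\end{proof}

\begin{defn}
Let $\mc G_n$ be the algebraic stack over $\Z$ of genus one curves $C\to S$ with sections $p_1,\dots,p_n$ of the smooth locus, such that every component of every geometric fiber contains some $p_i$. The sections are allowed to meet. Let $\mc U_n\subset\mc G_n$ be the open substack where they are pairwise disjoint.

For a non-empty $J\subset\{1,\dots,n\}$, let $\mc V_J\subset \mc G_n$ be the open substack where the $p_j$, $j\in J$, are pairwise disjoint and meet every component.
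\end{defn}

Forgetting the other sections identifies $\mc V_J$ with the $(n-|J|)$-fold fiber power of the smooth locus of the universal curve over $\mc U_{|J|}$. In particular, the morphism
\begin{equation}\label{forget}
\mc V_J\longrightarrow \mc U_{|J|}
\end{equation}
is smooth and quasi-projective.

\subsection{The coordinates of Lekili and Polishchuk}

Let $C$ be a genus one curve over an affine scheme, let $\omega$ generate $\lambda$, and let $p_i,p_j$ be disjoint sections of the smooth locus. By Riemann--Roch and the residue theorem, there is a function $h_{ij}\in H^0(C,\mc O(p_i+p_j))$ such that $h_{ij}\omega$ has residue $1$ along $p_i$ and $-1$ along $p_j$. It is unique up to adding a constant; see \cite[\S1.1]{LP19}. For four pairwise disjoint sections we put
\[c_{ijkl}:=h_{ij}(p_k)-h_{ij}(p_l).\]
The indices of $c_{ijkl}$ are always understood to be distinct. Multiplying $\omega$ by a unit divides $c_{ijkl}$ by that unit, so $c_{ijkl}\,\omega$ is a well-defined section of $\lambda$.

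Let $U_r\to\mc U_r$ be the $\Gm$-torsor of generators $\omega$ of $\lambda$.

\begin{thm}[{\cite[Theorem 1.4.2, Proposition 1.1.5, Corollary 1.1.6]{LP19}}]\label{LP}
Work over $\Z$ if $r\geq3$, and over $\Z[1/6]$ if $r\leq 2$. Then $U_r$ is an affine scheme of finite type, and the following hold.
\begin{enumerate}
\item[(a)] If $r\leq 5$, then $U_r\simeq\A^{r+1}$, with a linear action of $\Gm$ whose weights are positive.
\item[(b)] If $r\geq 5$, then the graded ring $\mc O(U_r)$ is generated by the functions $c_{ijkl}$, which have degree $1$.
\item[(c)] If $r\geq3$, then $U_{r+1}$ is isomorphic to the complement of the marked sections in the universal curve over $U_r$. For $C$ smooth, this isomorphism sends $(C,p_1,\dots,p_{r+1},\omega)$ to the point $p_{r+1}$ of the fiber over $(C,p_1,\dots,p_r,\omega)$.
\end{enumerate}
\end{thm}

In \cite{LP19} the curves are required to have arithmetic genus one and to satisfy $h^0(\mc O(p_i))=1$ for all $i$. This is equivalent to our condition. Indeed, by \cite[Lemma 1.1.1]{LP19} it says that a non-zero section of $\omega_C$ vanishes at no $p_i$. The resulting map $\mc O_C\to\omega_C$ is then injective, hence an isomorphism since both sheaves have Euler characteristic zero.

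For $r\geq 5$, the open substack of $\mc U_r$ on which some $c_{ijkl}$ is non-zero is the projective scheme $P_r:=\operatorname{Proj}\mc O(U_r)$.

\begin{lemma}\label{vanishing}
Let $p_1,\dots,p_5$ be distinct smooth points of a genus one curve $C$ over an algebraically closed field. All the $c_{ijkl}$ vanish if and only if $C$ is a star and the five points lie on five different components.
\end{lemma}

\begin{proof}
On the normalization of a component, $h_{ij}$ is constant, of degree one, or of degree two, according as the component contains none, one, or both of $p_i,p_j$. If the points lie on different components of a star, then $h_{ij}(p_k)$ is the value of $h_{ij}$ at the singular point for all $k\neq i,j$, and so all $c_{ijkl}$ vanish. There are four other cases.

(i) All five points lie on one component. Then $h_{12}$ cannot take the same value at $p_3$, $p_4$ and $p_5$.

(ii) Some component contains $p_i,p_k,p_l$ but not $p_j$. Then $h_{ij}$ is injective on it, so $c_{ijkl}\neq0$.

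(iii) Some component $Z$ contains two points $p_i,p_k$, and no component contains three. Choose $p_j$ and $p_l$ on two further components. The component of $p_l$ is joined to $Z$ by a chain of components on which $h_{ij}$ is constant. Hence $h_{ij}(p_l)$ is the value of $h_{ij}|_Z$ at a singular point of $C$, and this differs from $h_{ij}(p_k)$.

(iv) The points lie on five different components of a cycle. Choose $p_i,p_k,p_j,p_l$ in cyclic order. Then $h_{ij}(p_k)$ and $h_{ij}(p_l)$ are the values of $h_{ij}$ at the two nodes on the component of $p_i$, and these differ.
\end{proof}

\section{A smooth projective model over the integers}\label{sec:model}

In this section we construct $\widetilde X_n$. We assume throughout that $n\geq 5$.

\subsection{The scheme $X_n$}

\begin{constr}
Let $\mc Y_n\subset\mc G_n$ be the open substack of nodal curves, and put
\[\mc H_n:=\mc Y_n\cup\bigcup_{|J|\leq4}\mc V_J.\]
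This is the open substack of $\mc G_n$ obtained by removing the stars with five or more components. Let $X_n\subset\mc H_n$ be the open substack on which at least five of the marked points are distinct.
\end{constr}

\begin{lemma}\label{smooth}
The stack $X_n$ is a scheme, smooth and of finite type over $\Z$, of relative dimension $n$. It contains $\mc M_{1,n}$ as a dense open subscheme.
\end{lemma}

\begin{proof}
A geometric point of $X_n$ lies in $\mc V_J$, where $J$ indexes one marking at each marked point; thus $|J|\geq5$. By Lemma \ref{vanishing}, the morphism \eqref{forget} sends $X_n\cap\mc V_J$ into $P_{|J|}$. Hence $X_n$ has a finite open cover by quasi-projective $\Z$-schemes.

Nodal curves with smooth marked points have unobstructed deformations and can be smoothed. So $\mc Y_n$ is smooth over $\Z$, and $\mc M_{1,n}$ is dense in it. At any other point of $X_n$ the curve has at most four components, and we can find five distinct marked points which meet all of them. The point then lies in some $\mc V_J$ with $|J|=5$. By Theorem \ref{LP}(a) the stack $\mc U_5$ is smooth over $\Z$ and irreducible. Since \eqref{forget} is smooth, $\mc V_J$ is smooth over $\Z$ and $\mc M_{1,n}$ is dense in it.
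\end{proof}

\subsection{Properness}

Let $R$ be a discrete valuation ring with fraction field $K$, valuation $v$ and uniformizer $\varpi$. Let $(E,p_1,\dots,p_n)\in\mc M_{1,n}(K)$, and let $\omega$ be a non-zero regular differential on $E$. For $I\subset\{1,\dots,n\}$ with $|I|\geq5$, put
\[v_I(\omega):=\min\{v(c_{ijkl}) : i,j,k,l\in I\}.\]
This is finite by Lemma \ref{vanishing}, and $v_I(\varpi\omega)=v_I(\omega)-1$.

\begin{lemma}\label{valuation}
Suppose that $(E,p_1,\dots,p_n)$ extends to a point $(C,p_1,\dots,p_n)$ of $X_n(R)$, and that $\omega$ generates $\lambda$ over $R$. Let $d_{ab}$ be the intersection multiplicity of the sections $p_a$ and $p_b$. Then
\[v_I(\omega)=-\max\{d_{ab}: a,b\in I,\ a\neq b\}.\]
\end{lemma}

\begin{proof}
Let $d$ be the maximum on the right. If $d=0$, the $c_{ijkl}$ with indices in $I$ lie in $R$, and one of them is a unit by Lemma \ref{vanishing}. So assume that $d>0$.

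At each marked point $x$ of the special fiber, choose a relative local coordinate $z$ such that $\omega=\varepsilon\,dz$ with $\varepsilon(x)=1$. If $p_a$ passes through $x$, put $z_a:=z(p_a)$ and $g_a:=\varepsilon(p_a)^{-1}(z-z_a)^{-1}$ near $x$; if not, put $g_a:=0$ near $x$. We may choose $h_{ij}$ so that $h_{ij}-g_i+g_j$ is regular on $C$ near every such $x$. This is clear if $p_i$ and $p_j$ are disjoint. Otherwise we take a section $p_e$ disjoint from both and use $h_{ie}-h_{je}$.

Define an equivalence relation on $I$ by declaring $a\sim b$ if $a=b$ or $d_{ab}=d$. Some class has at least two elements. Choose an element $a_0$ in each class, and for $a\sim a_0$ let $t_a$ be the residue class of $(z_a-z_{a_0})/\varpi^d$. The $t_a$ within one class are distinct. For $i,j,k,l\in I$, the element $\varpi^dc_{ijkl}$ lies in $R$ and reduces to
\begin{equation}\label{leading}
w_{ik}-w_{jk}-w_{il}+w_{jl},\qquad\text{where}\quad
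w_{ab}:=\begin{cases}(t_b-t_a)^{-1}&\text{if }a\sim b,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
It remains to find indices for which \eqref{leading} is non-zero. If there is just one class, fix $i$ and $j$; the function $(t-t_i)^{-1}-(t-t_j)^{-1}$ has degree two, so it is not constant on the three or more remaining points $t_k$. If there are several classes and one has at least three elements, take $i,k,l$ in that class and $j$ outside it. If all classes have at most two elements, there are at least three classes; take $i\sim k$, and take $j$ and $l$ in two further classes.
\end{proof}

\begin{prop}\label{proper}
The scheme $X_n$ is proper over $\Z$.
\end{prop}

\begin{proof}
By Lemma \ref{smooth} and the valuative criterion relative to a dense open subscheme \cite{Sta}, it is enough to show that every $(E,p_1,\dots,p_n)\in\mc M_{1,n}(K)$ extends uniquely to $X_n(R)$. Call $\omega$ \emph{normalized} if $\max_{|I|=5}v_I(\omega)=0$. A normalized $\omega$ exists and is unique up to $R^\times$. Fix one, and choose $J$ maximal among the subsets with $|J|\geq5$ and $v_J(\omega)\geq0$.

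We first construct an extension. By Theorem \ref{LP}(b), the $K$-point $(E,(p_j)_{j\in J},\omega)$ of $U_{|J|}$ is an $R$-point. Let $C$ be the corresponding curve over $R$. Each $p_a$ with $a\notin J$ extends to a section of $C$. If this section were disjoint from all $p_j$, $j\in J$, then Theorem \ref{LP}(c) would give $v_{J\cup\{a\}}(\omega)\geq0$, against the choice of $J$. So it meets some $p_j$, and in particular lies in the smooth locus. We obtain a point of $\mc G_n(R)$ with at least five distinct marked points in the special fiber. If the geometric special fiber were a star with five or more components, Lemma \ref{vanishing} would give a subset $I\subset J$ with $|I|=5$ and $v_I(\omega)>0$. This is impossible, so our point lies in $X_n(R)$.

Now let $(C',p_1,\dots,p_n)\in X_n(R)$ be any extension. By Lemma \ref{valuation}, a generator of its Hodge bundle is normalized, so we may take it to be $\omega$. By the same lemma, $v_I(\omega)\geq0$ if and only if the sections indexed by $I$ are disjoint on $C'$. Thus $J$ indexes a maximal set of disjoint sections, and these meet every component of the special fiber. Hence $(C',(p_j)_{j\in J},\omega)$ is an $R$-point of the affine scheme $U_{|J|}$. It is determined by its generic point, and so are the remaining sections.
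\end{proof}

Since $\mc M_{1,n}$ is geometrically irreducible over $\Q$, all geometric fibers of $X_n$ are connected.

\subsection{A projective blow-up}

For $a\neq b$, let $\Delta_{ab}\subset X_n$ be the Cartier divisor on which $p_a=p_b$. Let
\[\sigma\colon\widetilde X_n\longrightarrow X_n\]
be the blow-up of the product of all the ideals $\mc O(-\Delta_{ab})+\mc O(-\Delta_{a'b'})$. It is the universal modification on which the local equations of the $\Delta_{ab}$ become totally ordered by divisibility. Locally this is the polydiagonal blow-up of Ulyanov \cite{Uly02}; a similar device is used for genus one curves in \cite{RSW19}.

\begin{lemma}\label{blowup}
The scheme $\widetilde X_n$ is smooth over $\Z$.
\end{lemma}

\begin{proof}
Fix a point of $X_n$, and let $J$ index one marking at each of its marked points. For $j\in J$ choose a local equation $z$ of the section $p_j$ in the universal curve over $P_{|J|}$, and put $z_a:=z(p_a)$ for every $a$ such that $p_a$ meets $p_j$ at our point. Near that point, the functions $z_a$ with $a\notin J$ define an \'etale morphism to $P_{|J|}\times\A^r$, where $r=n-|J|$. As $X_n$ is smooth, they define a smooth morphism to $\A^r_\Z$. The divisors $\Delta_{ab}$ through our point are cut out by the linear forms $z_a-z_b$, where $z_j=0$ for $j\in J$. So it suffices to prove that the corresponding blow-up $B$ of $\A^r_\Z$ is smooth.

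Let $x\in B$. List the forms $z_a-z_b$ so that each is divisible in $\mc O_{B,x}$ by the following ones. Let $y_1,\dots,y_r$ be those forms on the list which are linearly independent of their predecessors. They correspond to the edges of a spanning forest, and hence are coordinates on $\A^r_\Z$. The functions
\[t_i:=y_i/y_{i+1}\quad(i<r),\qquad t_r:=y_r\]
lie in $\mc O_{B,x}$. Let $A\subset \mc O_{B,x}$ be the localization of $\Z[t_1,\dots,t_r]$ dominated by $\mc O_{B,x}$.

Let $\ell$ be a form on the list, and let $y_i$ be the last of the $y$'s that does not come after $\ell$. Then $\ell$ is an integral combination of $y_1,\dots,y_i$, so $\ell=y_if$ with $f\in\Z[t_1,\dots,t_r]$. Since $\ell$ divides $y_i$ in $\mc O_{B,x}$, the element $f$ is a unit of $\mc O_{B,x}$, hence of $A$. Thus the forms are already totally ordered by divisibility in $A$. By the universal property of $B$, the ring $A$ dominates a local ring of $B$, which must be $\mc O_{B,x}$ because $B$ is separated. Therefore $\mc O_{B,x}=A$.
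\end{proof}

\begin{prop}\label{projective}
The scheme $\widetilde X_n$ is projective over $\Z$.
\end{prop}

\begin{proof}
For $|I|\geq5$, let $D_I$ be the Cartier divisor on $\widetilde X_n$ which is locally the largest of the $\sigma^*\Delta_{ab}$ with $a,b\in I$. Regard the $c_{ijkl}\,\omega$ with indices in $I$ as rational sections of $\sigma^*\lambda\otimes\mc O(D_I)$. The local ring of any non-generic point of $\widetilde X_n$ is dominated by a discrete valuation ring of the function field. By Lemma \ref{valuation}, the minimum of the valuations of our sections over such a ring is zero. Applying this to points of codimension one shows that the sections are regular, and applying it to all points shows that they generate the line bundle. They therefore define a morphism $\varphi_I\colon\widetilde X_n\to P_{|I|}$. Over $X_n\cap\mc V_I$ it is the composite of $\sigma$ and \eqref{forget}.

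Let $\varphi\colon\widetilde X_n\to\prod_IP_{|I|}$ be the product of the $\varphi_I$; it is proper by Proposition \ref{proper}. A geometric point of $X_n$ is determined by the partition recording which markings coincide, together with its image in $P_{|J|}$, where $J$ is a set of representatives for the partition. Hence $\sigma$ maps each geometric fiber of $\varphi$ to a finite set. A $\sigma$-ample line bundle is then ample on the fibers of $\varphi$, so it is $\varphi$-ample. As the target of $\varphi$ is projective over $\Z$, so is $\widetilde X_n$.
\end{proof}

\section{Comparison with the stack of nodal curves}\label{sec:comparison}

In this section and the next, all stacks are taken over $\CC$, and $H^*$ denotes singular cohomology with coefficients in $\F_2$. For a quotient stack this is equivariant cohomology. The stack $\mc H_n$ is smooth by Theorem \ref{LP}(a), and it contains $X_n$ and $\mc Y_n$ as open substacks.

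\begin{lemma}\label{even}
The groups $H^i(\mc H_n,X_n)$ and $H^i(\mc H_n,\mc Y_n)$ vanish for odd $i$.
\end{lemma}

\begin{proof}
We show that each of $X_n$ and $\mc Y_n$ is obtained from $\mc H_n$ by successively deleting closed substacks which are disjoint unions of stacks $[\A^e/\Gm]$. These are smooth and have cohomology only in even degrees. The lemma then follows from the Thom isomorphism and the exact sequences of triples.

To obtain $X_n$, delete for $r=1,2,3,4$ in turn the locus with exactly $r$ distinct marked points. It is a disjoint union of copies of $\mc U_r\simeq[\A^{r+1}/\Gm]$, one for each partition of $\{1,\dots,n\}$ into $r$ blocks.

To obtain $\mc Y_n$, delete for $r=4,3,2,1$ in turn the locus $\mc S_r$ of stars with exactly $r$ components. At each step $\mc S_r$ is closed, because what remains is the open substack $\mc Y_n\cup\bigcup_{|J|<r}\mc V_J$.

To describe $\mc S_r$, consider a star with $r$ components, one marked point on each, and a generator $\omega$ of the dualizing sheaf. On each affine line there is a unique coordinate $t$ which vanishes at the marked point and satisfies $\omega=dt$. A function $f$ regular at the singular point takes the same value at $t=\infty$ on all the lines, and the residues of $f\,dt$ at these $r$ points add up to zero. These are $r$ independent conditions, and $\delta=r$, so they define the local ring. Thus there is only one such pointed curve, and rescaling all the coordinates $t$ by a common factor is an automorphism of it. It is therefore the unique $\Gm$-fixed point of $U_r=\A^{r+1}$, namely the origin.

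It follows that for $|J|=r$ the stack $\mc S_r\cap\mc V_J$ is the preimage of $[\{0\}/\Gm]$ under \eqref{forget}. This is a disjoint union of stacks $[\A^{n-r}/\Gm]$, one for each way of distributing the other markings among the components. Hence $\mc S_r$ is a disjoint union of such stacks, indexed by the partitions of $\{1,\dots,n\}$ into $r$ blocks.
\end{proof}

\begin{cor}\label{transfer}
Let $y_0\in H^*(\mc Y_n)$ have even degree. There is a class $y\in H^*(\widetilde X_n)$ of the same degree such that $\theta(y)\neq0$ for every Steenrod operation $\theta$ of odd degree with $\theta(y_0)\neq0$.
\end{cor}

\begin{proof}
By Lemma \ref{even}, the restriction $H^*(\mc H_n)\to H^*(\mc Y_n)$ is surjective in even degrees, and $H^*(\mc H_n)\to H^*(X_n)$ is injective in odd degrees. The map $\sigma^*$ is injective, since $\sigma$ is a map of degree one between compact connected manifolds. Lift $y_0$ to $\mc H_n$, restrict the lift to $X_n$, and apply $\sigma^*$.
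\end{proof}

\section{Cohomology of the stack of nodal curves}\label{sec:nodal}

We now construct the class $y_0$ to which Corollary \ref{transfer} will be applied. Put $m:=n-1$.

The stack $\mc Y_n$ is Hassett's stack of weighted stable curves of genus one with all weights equal to $1/n$. It is a proper Deligne--Mumford stack, and keeping only $p_n$ defines a morphism $\mc Y_n\to\Mbar_{1,1}$ \cite[Theorems 2.1 and 4.3]{Has03}. The preimage $\mc Y_n^\circ$ of $\mc M_{1,1}$ is the $m$-fold fiber power of the universal elliptic curve.

Let $D:=\{q\in\CC:|q|<e^{-2\pi}\}$. The Tate curve over $D$, with fibers $E_q=\CC^\times/q^\Z$ for $q\neq0$, identifies $[D/\{\pm1\}]$ with an open neighborhood of the cusp in $\Mbar_{1,1}$. Here $-1$ acts trivially on $D$ and by inversion on the curve. Put
\[W:=\mc Y_n\times_{\Mbar_{1,1}}D.\]
The form $dz/z$ on the Tate curve gives a generator $\omega$ of $\lambda$ on $W$. An automorphism of a curve in $\mc Y_n$ which fixes $\omega$ and the markings is trivial. So $W$ is a complex manifold, proper over $D$, with an action of $\{\pm1\}$. Writing $W^*$ for the locus $q\neq0$, we have an open cover
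\begin{equation}\label{cover}
\mc Y_n=\mc Y_n^\circ\cup[W/\{\pm1\}],\qquad \mc Y_n^\circ\cap[W/\{\pm1\}]=[W^*/\{\pm1\}].
\end{equation}

\subsection{The cohomology of a fiber}

Fix a real number $q>0$ in $D$ and put $E:=E_q$, so that the fiber of $W$ over $q$ is $E^m$. We write $H^*_\pm$ for $\{\pm1\}$-equivariant cohomology, and identify $H^*_\pm(\mathrm{pt})$ with $\F_2[u]$.

Let $V:=E[2]$, written additively, and let $\langle\ ,\ \rangle$ be the non-zero alternating form on $V$. Let $\alpha,\beta\in V$ be the classes of $-1$ and $q^{1/2}$. The monodromy group $\mathrm{SL}_2(\Z)$ acts on the real torus $E$, and it acts on $V$ through the full group $\mathrm{GL}(V)$. The monodromy $T$ around $q=0$ satisfies
\[T\alpha=\alpha,\qquad T\beta=\alpha+\beta.\]

\begin{constr}
The fixed locus of $-1$ on $E^m$ is $V^m$. For $c\in H^d_\pm(E^m)$ and $x\in V^m$, define $c(x)\in\F_2$ by $c|_x=c(x)u^d$. We attach to $c$ the multilinear form
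\[\mu(c)\colon V^m\to\F_2,\qquad \mu(c)(v_1,\dots,v_m):=\sum_{x\in V^m}\langle v_1,x_1\rangle\cdots\langle v_m,x_m\rangle\,c(x).\]
The map $\mu$ is linear and $\mathrm{SL}_2(\Z)$-equivariant.
\end{constr}

Consider the circles
\[S_\alpha:=\{wq^{1/2}:|w|=1\},\qquad S_\beta:=\{-q^{t}:t\in\R/\Z\}\]
in $E$. Inversion acts on each of them as a reflection. For $v\in\{\alpha,\beta\}$, its fixed points on $S_v$ are the two elements $x\in V$ with $\langle v,x\rangle=1$. For $e\in\{\alpha,\beta\}^m$ put $S_e:=\prod_iS_{e_i}\subset E^m$. We let $-1$ act antipodally on the sphere $S^s$.

\begin{lemma}\label{fiber}
(a) If $c\in H^d_\pm(E^m)$ is the restriction of a class on $\mc Y_n^\circ$, then $\mu(c)$ is $\mathrm{GL}(V)$-invariant.

(b) Let $f\colon V^m\to\F_2$ be a $T$-invariant multilinear form. There is a class $\tilde f\in H^m_\pm(W^*)$ whose restriction to each $x\in V^m$ is $f(x)u^m$.

(c) If the function $x\mapsto c(x)$ is a multilinear form $f$, then $\mu(c)=f$.

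(d) If $c\in H^{m+s}_\pm(E^m)$ with $s\geq0$, and $e\in\{\alpha,\beta\}^m$, then $\mu(c)(e)$ is the value of the pull-back of $c$ on the fundamental class of $(S_e\times S^s)/\{\pm1\}$.
\end{lemma}

\begin{proof}
(a) The stack $\mc Y_n^\circ$ has the homotopy type of the homotopy quotient of $E^m$ by $\mathrm{SL}_2(\Z)$. So $c$ is invariant under this group, and hence so is $\mu(c)$.

(b) Write $E=\CC/\Lambda$, so that $H^1_\pm(E)=\operatorname{Hom}(\Lambda\rtimes\{\pm1\},\F_2)$. A linear form $\ell$ on $V$ defines the homomorphism $(\gamma,\pm1)\mapsto\ell(\gamma/2)$. The stabilizer of $\gamma/2\in\CC$ is generated by $(\gamma,-1)$, so this class restricts to $\ell(x)u$ at $x\in V$. Taking external products gives an equivariant linear map from multilinear forms to $H^m_\pm(E^m)$, and the image of $f$ restricts to $f(x)u^m$ at $x\in V^m$. This image is $T$-invariant, so it extends to $W^*$ by the Wang sequence.

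(c) This follows from the identity $\sum_{x\in V}\langle v,x\rangle x=v$.

(d) The value in question is the coefficient of $u^s$ in the equivariant integral of $c$ over $S_e$. At each fixed point of $S_e$ the tangent space is a sum of $m$ sign representations, with Euler class $u^m$. By the localization formula \cite[\S5.3]{AP93}, the integral is $u^s\sum_{x\in S_e\cap V^m}c(x)=\mu(c)(e)u^s$.
\end{proof}

\subsection{Classes which extend over the cusp}

The circle $S_\alpha$ is a vanishing cycle. The next proposition says that a cycle with more than half of its directions of this kind dies in $W$. It is an equivariant instance of the collapsing of tori in a semistable degeneration \cite{Cle77}.

\begin{prop}\label{cusp}
Let $s\geq0$, and let $c\in H^{m+s}_\pm(E^m)$ be the restriction of a class in $H^{m+s}_\pm(W)$. Let $e\in\{\alpha,\beta\}^m$, and put $I:=\{i:e_i=\alpha\}$ and $J:=\{j:e_j=\beta\}$. If $|I|>|J|+s$, then $\mu(c)(e)=0$.
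\end{prop}

\begin{proof}
We denote the class on $W$ by $c$ as well.

\textit{Step 1. A torus action.} Let $\xi$ be the vertical vector field dual to $\omega$ on the smooth locus of the universal curve over $W$. Each connected component of the smooth locus of a fiber is $\CC^\times/q^\Z$ or $\CC^\times$, and on it $\xi=z\,\partial/\partial z$ in a suitable coordinate. The real flow of $\sqrt{-1}\,\xi$ is therefore a smooth action of the circle. Moving each $p_i$, $i\in I$, by this action, we obtain a smooth action of $\T:=(S^1)^I$ on $W$. Together with the involution, it gives an action of $G:=\T\rtimes\{\pm1\}$.

Let $Z\subset W$ be the closed set of points whose stabilizer in $\T$ is infinite. The manifold $W$ has the structure of a $G$-CW complex \cite{Ill83}, and $Z$ is a subcomplex. So there is an invariant open neighborhood $O$ of $Z$ which deformation retracts equivariantly onto $Z$.

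\textit{Step 2. A family of cycles.} The vectors in $\R^I$ whose coordinates take at most $|J|$ distinct values form a finite union of subspaces of dimension at most $|J|$. Since $s+1+|J|\leq|I|$, there is a linear map $L=(L_i)\colon\R^{s+1}\to\R^I$ such that for every $x\in S^s$ the numbers $L_i(x)$ take more than $|J|$ distinct values. After rescaling, we may assume that $|L_i(x)|<1/2$ on $S^s$.

Put $B:=(\R/\Z)^J\times S^s$ and $M:=\T\times B$. Let $\T$ act on $M$ by translation, and let $-1$ act by $(w,t,x)\mapsto(w^{-1},-t,-x)$. For real $q'>0$ in $D$, define a $G$-map $\psi_{q'}\colon M\to W$ by sending $(w,t,x)$ to the curve $E_{q'}$ with the markings
\[p_i=w_i\,(q')^{1/2+L_i(x)}\quad(i\in I),\qquad p_j=-(q')^{t_j}\quad(j\in J),\qquad p_n=1.\]
Changing $q'$ and shrinking $L$ to zero are $G$-homotopies. By Lemma \ref{fiber}(d), for every $q'$ the number $\mu(c)(e)$ is the value of $\psi_{q'}^*c$ on the fundamental class of $M/\{\pm1\}$.

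\textit{Step 3. We claim that $\psi_{q'}(M)\subset O$ for small $q'$.} Since $M$ is compact and $W\to D$ is proper, it is enough to prove the following: if $q'\to0$ along a sequence, if points of $M$ converge to $(w,t,x)$, and if their images converge to a point $(C,p_1,\dots,p_n)$ of $W$, then this point lies in $Z$.

Put $t_i:=1/2+L_i(x)$ for $i\in I$ and $t_n:=0$, so that $t_a\in\R/\Z$ is defined for all $a$. Suppose that $p_a$ and $p_b$ lie on one component of $C$. A path joining them in the smooth locus deforms to the nearby fibers, and the integrals of $\omega$ along the deformed paths are bounded. The real part of such an integral is $\tau\log q'$, where the class of $\tau$ in $\R/\Z$ converges to $t_b-t_a$. Therefore $t_a=t_b$.

By the choice of $L$, some $t_i$ with $i\in I$ differs from $t_n$ and from all $t_j$ with $j\in J$. The component of $C$ containing $p_i$ then carries only markings indexed by $I$. Rotating this component is an automorphism of $C$ which preserves $\omega$. So the circle in $\T$ which rotates all of these markings together fixes our point of $W$. This proves the claim.

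\textit{Step 4. Conclusion.} For small $q'$, the map $\psi_{q'}$ is $G$-homotopic to a map $\psi\colon M\to Z$. Let $\overline M$ be the image of $(\psi,\mathrm{pr}_B)\colon M\to Z\times B$. It is compact, $\{\pm1\}$ acts freely on it, and $\psi^*c$ is pulled back from the sheaf cohomology of $\overline M/\{\pm1\}$. The fibers of
\[\overline M/\{\pm1\}\longrightarrow B/\{\pm1\}\]
are $\T$-orbits in $Z$, so they are tori of dimension less than $|I|$. The base is a manifold of dimension $|J|+s$. By the Leray spectral sequence, $\overline M/\{\pm1\}$ has no cohomology in degree $|I|+|J|+s=m+s$. Hence $\psi^*c=0$.
\end{proof}

\subsection{A dimension count}

\begin{lemma}\label{count}
Let $N\geq1$ be odd, and let $m=2\nu+1$ with $\pi\nu\geq9(N+2)^2$. Let $\Sigma\subset\{\alpha,\beta\}^m$ be the set of tuples with at most $\rho:=\nu-(N+1)/2$ entries equal to $\beta$. There is a $T$-invariant multilinear form $f\colon V^m\to\F_2$ whose restriction to $\Sigma$ is not the restriction of a $\mathrm{GL}(V)$-invariant multilinear form.
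\end{lemma}

\begin{proof}
The element $T$ has order $2$ in $\mathrm{GL}(V)\simeq S_3$, and $V$ is a free $\F_2[\langle T\rangle]$-module. So $V^{\otimes m}$ and its dual are free as well.

An element of order $3$ acts on $V$ with the two primitive cube roots of unity as eigenvalues. As $m$ is odd, the forms fixed by it make up a space of dimension $(2^m-2)/3$. This space is a direct summand of $(V^{\otimes m})^\vee$ as an $S_3$-module, hence it is free over $\F_2[\langle T\rangle]$. The space of $\mathrm{GL}(V)$-invariant forms therefore has dimension $(4^\nu-1)/3$.

Next, identify $V$ with the space of functions on $\F_2$, by sending $\alpha$ to the constant function $1$ and $\beta$ to the identity function. Then $V^{\otimes m}$ is the space of functions on $\F_2^m$, the element $T$ acts as translation by $(1,\dots,1)$, and $\Sigma$ spans the space $F_\rho$ of polynomial functions of degree at most $\rho$. By freeness, the $T$-invariant forms are those of the shape $g\circ(1+T)$. Their restrictions to $F_\rho$ thus form a space of dimension $\dim(1+T)F_\rho$. After a linear change of coordinates, $T$ becomes translation by the first basis vector, and $(1+T)F_\rho$ becomes the space of polynomial functions of degree at most $\rho-1$ in the other $2\nu$ variables. Using $\binom{2\nu}{\nu}\leq4^\nu/\sqrt{\pi\nu}$, we find
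\[\dim(1+T)F_\rho=\sum_{j\leq\nu-(N+3)/2}\binom{2\nu}{j}\geq\frac12\left(4^\nu-(N+2)\binom{2\nu}{\nu}\right)\geq\frac{4^\nu}{3}.\]
This exceeds $(4^\nu-1)/3$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{steenrod}}

The scheme $\widetilde X_n$ is smooth and projective over $\Z$ by Lemma \ref{blowup} and Proposition \ref{projective}, and it is birational to $\mc M_{1,n}$ by Lemma \ref{smooth}. By \eqref{bound}, Lemma \ref{count} applies to $m=n-1$. Let $f$ be the form that it provides, and let $\tilde f$ be as in Lemma \ref{fiber}(b). Put
\[y_0:=\partial\tilde f\in H^n(\mc Y_n),\]
where $\partial$ is the Mayer--Vietoris boundary map of the cover \eqref{cover}.

Let $\theta$ be a Steenrod operation of degree $s\leq N$ with $\theta(u)\neq0$, so that $\theta(u)=u^{s+1}$. Since $m-1$ is divisible by $2^t>N$, all operations of degree between $1$ and $N$ kill $u^{m-1}$. The Cartan formula gives $\theta(u^m)=u^{m+s}$. Hence $\theta(\tilde f)$ restricts to $f(x)u^{m+s}$ at each $x\in V^m$, and by Lemma \ref{fiber}(c),
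\[\mu\big(\theta(\tilde f)|_{E^m}\big)=f.\]

Suppose that $\theta(y_0)=0$. As $\partial$ commutes with $\theta$, the class $\theta(\tilde f)$ is then the sum of the restrictions of a class $c_1$ on $\mc Y_n^\circ$ and a class $c_2$ on $[W/\{\pm1\}]$. Thus
\[f=\mu(c_1|_{E^m})+\mu(c_2|_{E^m}).\]
The first summand is $\mathrm{GL}(V)$-invariant by Lemma \ref{fiber}(a). In any $e\in\Sigma$ the entries $\alpha$ outnumber the entries $\beta$ by at least $m-2\rho=N+2>s$, so the second summand vanishes on $\Sigma$ by Proposition \ref{cusp}. This contradicts the choice of $f$. Therefore $\theta(y_0)\neq0$.

Since $n$ is even, Corollary \ref{transfer} gives a class $y\in H^n(\widetilde X_n)$ such that $\theta(y)\neq0$ for all $\theta$ as above of odd degree. In particular $\Sq^1y\neq0$, so $y\neq0$, which settles degree zero. No other degrees occur, because the classes $u^{2^j}$ span a subspace stable under the Steenrod algebra. \qed

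\section{Applications to algebraic cycles}\label{sec:applications}

Let $\delta$ denote the Bockstein homomorphism from mod $2$ cohomology to integral cohomology. Its image is killed by $2$, and its reduction modulo $2$ is $Q_0:=\Sq^1$. Put $Q_1:=\Sq^3+\Sq^2\Sq^1$. Both $Q_0$ and $Q_1$ are derivations, and $Q_0u=u^2$, $Q_1u=u^4$.

\begin{proof}[Proof of Theorem \ref{main}]
(1) The conditions \eqref{bound} hold for $N=1$, $t=1$ and $n=54$. Let $X:=\widetilde X_{54}$, and let $y$ be as in Theorem \ref{steenrod}. Then $Q_0y\neq0$, so $\delta(y)\in H^{55}(X(\CC);\Z)$ has order $2$.

(2) The conditions \eqref{bound} hold for $N=3$, $t=2$ and $n=146$. We obtain a class $y$ of degree $146$ on $\widetilde X_{146}$ with $Q_0y\neq0$ and $Q_1y\neq0$. By Poincar\'e duality there is a mod $2$ class $y'$ of degree $145$ with $(Q_0y)y'\neq0$. On a closed orientable manifold, $Q_0$ vanishes on classes of degree one less than the dimension. Hence $y\,Q_0y'=(Q_0y)y'$, and so $Q_0y'\neq0$. Put
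\[X':=\widetilde X_{146}\times\widetilde X_{146},\qquad z:=\delta(y\times y')\in H^{292}(X'(\CC);\Z).\]
If $\bar z$ is the reduction of $z$ modulo $2$, then
\[Q_1\bar z=Q_1Q_0y\times y'+Q_1y\times Q_0y'+Q_0y\times Q_1y'+y\times Q_1Q_0y'.\]
The four terms lie in different K\"unneth components, and the second is non-zero. Since $\Sq^1\bar z=0$, we get $\Sq^3\bar z=Q_1\bar z\neq0$. By Atiyah and Hirzebruch \cite{AH62}, $\Sq^3$ vanishes on the mod $2$ class of every algebraic cycle on a smooth complex projective variety. So $z$ is not algebraic. It has order $2$, and hence it is an integral Hodge class.
\end{proof}

\begin{cor}\label{tate}
For every odd prime $p$, the group $H^{292}_{\text{\rm\'et}}(X'_{\overline\F_p},\Z_2(146))$ contains a class of order $2$ which is not in the image of $CH^{146}(X'_{\overline\F_p})\otimes\Z_2$. In particular, the integral Tate conjecture fails for $X'_{\overline\F_p}$.
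\end{cor}

\begin{proof}
Artin's comparison theorem and smooth proper base change identify the $2$-adic cohomology of $X'_{\overline\F_p}$ with that of $X'(\CC)$, compatibly with reduction modulo $2$ and with Steenrod operations. The class corresponding to $z$ is torsion, so it is fixed by an open subgroup of the Galois group. It is not algebraic, because $Q_1$ vanishes on algebraic classes in the mod $2$ \'etale cohomology of a smooth variety over $\overline\F_p$; see \cite{PY15}.
\end{proof}

\begin{cor}
There is a smooth projective $\Z$-scheme, all of whose fibers are rational varieties, whose singular cohomology contains a non-algebraic class of order $2$ and even degree.
\end{cor}

\begin{proof}
Embed $X'$ in a projective space over $\Z$ with codimension at least $2$, and blow it up. The blow-up formulas for cohomology and for Chow groups are compatible with the cycle class map. So $z$ gives a non-algebraic class of order $2$ and degree $294$.
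\end{proof}

\begin{cor}
Every non-zero element of the mod $2$ Steenrod algebra acts non-trivially on $H^*(Z(\CC);\F_2)$ for some smooth projective $\Z$-scheme $Z$.
\end{cor}

\begin{proof}
We may assume that the element $\theta$ is homogeneous, of degree at most $N$ for some odd $N$. Take $\widetilde X_n$ and $y$ as in Theorem \ref{steenrod}. That theorem provides a linear map $\phi\colon H^*(\widetilde X_n(\CC);\F_2)\to\F_2[u]$ with $\phi(\theta'y)=\theta'u$ for all $\theta'$ of degree at most $N$. Let $Z$ be the product of $N$ copies of $\widetilde X_n$. By the Cartan formula, $\phi^{\otimes N}$ sends $\theta(y\times\dots\times y)$ to $\theta(u\times\dots\times u)$. The latter class is non-zero by \cite[Chapter I, \S3]{SE62}.
\end{proof}

\begin{rmk}
The torsion in Theorem \ref{main}(1) is also visible in characteristic $2$. By \cite[Theorem 1.1]{BMS18}, the length of the torsion in the crystalline cohomology of the special fiber of a smooth proper $\Z_2$-scheme is at least the length of the torsion in the $2$-adic \'etale cohomology of its geometric generic fiber, in each degree. Hence $H^{55}_{\mathrm{crys}}(X_{\F_2}/\Z_2)$ has non-zero torsion.
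\end{rmk}

\end{document}
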